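\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}[1]{\mathcal{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The non-commutative Khintchine inequalities for $p=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the lower non-commutative Khintchine inequality for distribution functions: the coefficients of a Rademacher sum split into a column part and a row part whose distribution functions are dominated, at every level and with absolute constants, by that of the sum. No integrability is needed, and the result extends to any orthonormal system in a tracial probability space that satisfies the Khintchine inequality for one exponent below $2$. We deduce Pisier's conjecture that operators from a Hilbert space to a non-commutative $L_p$-space, $0<p<1$, factor through $L_2$ by means of a single density. Finally, we find the best exponent in the H\"older inequality of Pisier and Ricard for commutators and anticommutators, and we bound the complex Gaussian Khintchine constant by $\sqrt{2/p}$ for $0<p\le1$.
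\end{abstract}

2020 MSC 46L51, 46L52, 47A63, 60B20
\bigskip

The non-commutative Khintchine inequalities go back to Lust-Piquard \cite{LP}. They compare a random sum
$$S=\sum\nolimits_k r_k\otimes x_k,$$
where $(r_k)$ is the Rademacher sequence and the $x_k$ are operators affiliated with a semifinite von Neumann algebra $(M,\tau)$, with the column and row square functions
$$|x|_c=\Big(\sum x_k^*x_k\Big)^{\frac12},\qquad |x|_r=\Big(\sum x_kx_k^*\Big)^{\frac12}.$$
For $0<p\le2$ the quasi-norm $\|S\|_p$ is equivalent to
$$|||x|||_p=\inf_{x_k=a_k+b_k}\big\{\big\||a|_c\big\|_p+\big\||b|_r\big\|_p\big\}.$$
The upper estimate of $\|S\|_p$ is elementary. Our subject is the lower one,
\begin{equation}\label{kh}
|||x|||_p\le\beta_p\|S\|_p.
\end{equation}

It was obtained in \cite{LP} for $p>1$, and by Lust-Piquard and Pisier \cite{LPP} for $p=1$, a case in which Haagerup and Musat \cite{HM} later found the best constant for complex Gaussian variables. Pisier and Ricard \cite{PR} reached all $p>0$ by completing an extrapolation scheme from \cite{P}. Cadilhac \cite{C1} then showed that, for each $p>0$, one decomposition serves all the interpolation spaces between $L_p$ and $L_\infty$; see also \cite{C2}. His theorem, recalled in \S\ref{s1}, is the strongest form of \eqref{kh} that we know of. It compares integrals of $p$-th powers of singular numbers, with a constant depending on $p$.

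The purpose of this paper is to compare the singular numbers themselves. Let $\lambda_t(y)$ be the trace of the spectral projection $1_{(t,\infty)}(|y|)$. We show in \S\ref{s2} that any finite sequence of $\tau$-measurable operators has a decomposition $x_k=a_k+b_k$ such that
\begin{equation}\label{dist}
\forall t>0\qquad \max\{\lambda_{27t}(|a|_c),\ \lambda_{27t}(|b|_r)\}\le76\,\lambda_t(S).
\end{equation}
Integration in $t$ gives the inequalities of \cite{PR} and \cite{C1}, now with the same decomposition for all $p$. It also shows that the best constant in \eqref{kh} satisfies
$$2^{\frac1p-\frac12}\le\beta_p\le54\cdot76^{\frac1p}.$$
Moreover, \eqref{dist} characterizes the Rademacher series that converge in measure when $\tau$ is finite. The proof of \eqref{dist} uses no earlier Khintchine inequality. It rests on a rescaling of the coefficients and a fourth moment estimate.

In \S\ref{s3} we prove the non-commutative Maurey factorization for $0<p<1$ conjectured in \cite[\S5]{P}. The version in \cite{PR} involves a net of averages over densities, where we obtain one density.

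In \S\ref{s4} we return to the H\"older type inequality on which \cite{PR} is based. We show that it holds with the same exponent as in the commutative case, which answers a question in \cite[\S1]{PR}.

In \S\ref{s5} we show that for complex Gaussian variables and $0<p\le1$ one can take $\beta_p=\sqrt{2/p}$. At $p=1$ this is the sharp constant of \cite{HM}.

We record some standard facts, for which we refer to \cite{FK}. The algebra $L_0(\tau)$ of $\tau$-measurable operators is a complete topological $*$-algebra for convergence in measure, and its positive cone is closed. The singular numbers are determined by
$$\mu_s(y)\le t\iff\lambda_t(y)\le s.$$
They are invariant under the adjoint, and multiplication by contractions does not increase them. For $y,y'\in L_0(\tau)$ and a projection $e\in M$ we have
\begin{equation}\label{sing}
\mu_{s+s'}(y+y')\le\mu_s(y)+\mu_{s'}(y'),\qquad \|ye\|\le t\ \Rightarrow\ \lambda_t(y)\le\tau(1-e).
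\end{equation}
Both $\mu_s$ and $\|\cdot\|_p$ are lower semicontinuous for convergence in measure. A norm without subscript on $M$ is the operator norm.

\section{The case $\pmb{0<q<2}$ from \cite{PR} and \cite{C1}}\label{s1}

We first state the known results in their general setting, and then prepare two tools.

Let $(N,\varphi)$ be a von Neumann algebra with a normal faithful tracial state, and let $(\xi_k)$ be orthonormal in $L_2(\varphi)$. The trace $\tau$ on $M$ is normal, faithful and semifinite. For a finite sequence $x=(x_k)$ in $L_0(\tau)$ we put
$$S=\sum\xi_k\otimes x_k.$$
It is understood that each $\xi_k\otimes x_k$ is $\varphi\otimes\tau$-measurable. This is automatic if $\xi_k$ is bounded, if $\tau$ is finite, or if $x_k\in L_p(\tau)$ with $p\le2$. We write $yxz$ for the sequence $(yx_kz)$, and
$$\|x\|_2^2=\sum\|x_k\|_2^2,\qquad \|x\|_{rc}^2=\big\||x|_c^2+|x|_r^2\big\|.$$
Note that $\|y^*xy\|_{rc}\le\|y\|^2\|x\|_{rc}$ for $y\in M$. Following \cite{P,PR}, we consider the property
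\[
(K_q)\qquad |||x|||_q\le\beta_q\|S\|_q\quad\text{for all finite sequences $x$ in $L_q(\tau)$.}
\]

\begin{thm}[\cite{PR,C1}]\label{old}
If $(K_q)$ holds, uniformly in $(M,\tau)$, for one $q\in(0,2)$, then $(K_p)$ holds for every $p\in(0,2)$. Moreover, given $p\in(0,1]$, any finite sequence of bounded operators with supports of finite trace has a decomposition $x=a+b$ such that
\begin{equation}\label{cad}
\forall s>0\qquad\int_0^s\big(\mu_u(|a|_c)^p+\mu_u(|b|_r)^p\big)\,du\le C_p\int_0^s\mu_u(S)^p\,du.
\end{equation}
\end{thm}

The passage to smaller exponents is due to Pisier and Ricard. The passage to larger ones and \eqref{cad} are due to Cadilhac, who works with an almost optimal decomposition in $L_p$. An estimate such as \eqref{cad} does not transfer rapid decay of $\mu(S)$ to the square functions, and it is void outside $L_p+L_\infty$.

We will not need Theorem \ref{old}. All that we use about $(\xi_k)$ is the next lemma, a Paley--Zygmund estimate for sequences that are already well normalized. The fourth moment computation in it is classical; compare \cite{HM}.

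\begin{lem}\label{pz}
Assume $(K_q)$ for some $0<q<2$. There are $\delta,\kappa>0$, depending only on $q$ and $\beta_q$, with the following property. Let $e$ be a projection with $m=\tau(e)<\infty$, and let $w$ be a finite sequence in $M$ such that $w=we$ or $w=ew$, and
$$|w|_c\le1,\qquad|w|_r\le1,\qquad\|w\|_2^2\ge\tfrac38m.$$
Then $W=\sum\xi_k\otimes w_k$ satisfies $m\le\kappa\lambda_\delta(W)$. For the Rademacher functions this holds with $\delta=8^{-\frac12}$ and $\kappa=18$.
\end{lem}

\begin{proof}
We may assume $m>0$. Put $v=\|w\|_2^2=\|W\|_2^2$. Then $v\le m$, and the support of $|W|$ has trace at most $m$.

In the Rademacher case, expanding the fourth power gives
$$\|W\|_4^4=\tau(|w|_c^4)+\tau(|w|_r^4)+\sum_{k,l}\tau\big((w_k^*w_l)^2\big)-2\sum_k\|w_k\|_4^4.$$
The third term is at most $\sum_{k,l}\|w_k^*w_l\|_2^2=\tau(|w|_r^4)$, so $\|W\|_4^4\le3v$. Splitting $|W|$ at the level $\delta$ and using Cauchy--Schwarz, we get
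$$v\le\delta^2m+\big(3v\lambda_\delta(W)\big)^{\frac12}.$$
Since $\delta^2m\le v/3$, it follows that $\lambda_\delta(W)\ge4v/27\ge m/18$.

In general, let $w=a+b$ in $L_q(\tau)$, and set $e_1=1_{(1,\infty)}(|a|_c)$ and $e_2=1_{(1,\infty)}(|b|_r)$. From
$$w=we_1+e_2w(1-e_1)+(1-e_2)(a+b)(1-e_1)$$
and $\min(u^2,1)\le u^q$ we obtain
\begin{align*}
v^{\frac12}&\le\tau(e_1)^{\frac12}+\|a(1-e_1)\|_2+\tau(e_2)^{\frac12}+\|(1-e_2)b\|_2\\
&\le\sqrt2\,\Big(\big\||a|_c\big\|_q^{\frac q2}+\big\||b|_r\big\|_q^{\frac q2}\Big).
\end{align*}
Hence $v\le8|||w|||_q^q\le8\beta_q^q\|W\|_q^q$. Define $\delta$ by $2\delta^q=3/(64\beta_q^q)$. By H\"older's inequality,
$$2\delta^qm\le\|W\|_q^q\le\delta^qm+m^{\frac q2}\lambda_\delta(W)^{1-\frac q2}.$$
This is the conclusion with $\kappa=\delta^{-2q/(2-q)}$.
\end{proof}

The normalization will come from the equation for the Cauchy transform of an operator valued semicircular element. Its solution by iteration is due to Helton, Rashidi Far and Speicher. We include a proof, which also gives the monotonicity that we need.

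\begin{lem}[cf.\ \cite{HRS}]\label{scal}
Let $x$ be a finite sequence in $M$. There is a non-decreasing family $(g_t)_{t>0}$ of invertible elements of $M$, with $0\le g_t\le1$, such that $z=t^{-1}g_t^{1/2}xg_t^{1/2}$ satisfies
\begin{equation}\label{dys}
|z|_c^2+|z|_r^2=1-g_t.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta(y)=\sum(x_k^*yx_k+x_kyx_k^*)$ and $T(y)=(1+t^{-2}\eta(y))^{-1}$ for $0\le y\le1$. Put $\Lambda=t^{-2}\|\eta(1)\|$ and $\rho=\Lambda/(1+\Lambda)<1$. If $0\le y,y'\le1$ and $y\le(1+\vp)y'$, then
$$1+t^{-2}\eta(y)\le1+(1+\vp)t^{-2}\eta(y')\le(1+\rho\vp)\big(1+t^{-2}\eta(y')\big),$$
so that $T(y')\le(1+\rho\vp)T(y)$.

Let $y_n=y_n(t)=T^n(1)$. We have $y_1\le y_0\le(1+\Lambda)y_1$. By induction, each of $y_n,y_{n+1}$ is at most $1+\Lambda\rho^n$ times the other. Thus $y_n$ converges in norm to some $g_t$ with $(1+\Lambda)^{-1}\le g_t\le1$ and
$$g_t^{-1}=1+t^{-2}\eta(g_t).$$
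Multiplication by $g_t^{1/2}$ on both sides gives \eqref{dys}.

For $s<t$, the two inequalities $y_n(s)\le y_n(t)$ and $t^{-2}y_n(t)\le s^{-2}y_n(s)$ hold when $n=0$. They pass from $n$ to $n+1$ because
$$y_{n+1}(t)=\big(1+\eta(t^{-2}y_n(t))\big)^{-1},\qquad t^{-2}y_{n+1}(t)=\big(t^2+\eta(y_n(t))\big)^{-1}.$$
Therefore $g_s\le g_t$.
\end{proof}

\section{The new case $\pmb{p=0}$}\label{s2}

We keep the notation of \S\ref{s1}. Here is the main result.

\begin{thm}\label{main}
Assume $(K_q)$ for some $0<q<2$. There are constants $A$ and $B$, depending only on $q$ and $\beta_q$, such that the following holds for any finite sequence $x$ in $L_0(\tau)$.
\begin{itemize}
\item[\rm(i)] There is a non-decreasing family $(P_t)_{t>0}$ of projections in $M$ such that
$$\tau(1-P_t)\le A\lambda_t(S)\quad\text{and}\quad\|P_txP_t\|_{rc}\le Bt.$$
\item[\rm(ii)] There is a decomposition $x=a+b$ in $L_0(\tau)$ such that for all $t>0$
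$$\lambda_{Bt}(|a|_c)\le A\lambda_t(S)\quad\text{and}\quad\lambda_{Bt}(|b|_r)\le A\lambda_t(S).$$
\end{itemize}
For the Rademacher functions one can take $A=76$ and $B=27$.
\end{thm}

In terms of singular numbers, (ii) says that $\mu_{As}(|a|_c)$ and $\mu_{As}(|b|_r)$ are at most $B\mu_s(S)$ for every $s>0$. In particular it gives \eqref{cad} for all $p$ at once, with $C_p=2AB^p$.

\begin{cor}
The decomposition in {\rm(ii)} satisfies
$$\tau\big(\Phi(|a|_c)\big)+\tau\big(\Phi(|b|_r)\big)\le2A\,(\varphi\otimes\tau)\big(\Phi(B|S|)\big)$$
for every non-decreasing left continuous $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$. Moreover, $(K_p)$ holds for $0<p\le2$ with $\beta_p\le2BA^{1/p}$. For the Rademacher functions, the best $\beta_p$ lies between $2^{\frac1p-\frac12}$ and $54\cdot76^{\frac1p}$.
\end{cor}

\begin{proof}
Integrate each inequality in (ii) against the Stieltjes measure of $t\mapsto\Phi(Bt)$. The choice $\Phi(t)=t^p$ gives the upper bounds on $\beta_p$. The lower bound comes from the scalar sum $r_1+r_2$.
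\end{proof}

\begin{cor}
Let $\tau$ be finite and let $(x_k)_{k\ge1}$ be a sequence in $L_0(\tau)$. Then $\sum r_k\otimes x_k$ converges in measure if and only if one can write $x_k=a_k+b_k$ so that $\sum a_k^*a_k$ and $\sum b_kb_k^*$ converge in measure.
\end{cor}

\begin{proof}
If the series converges, choose $n_1<n_2<\cdots$ so that its block $S_j$ over $(n_j,n_{j+1}]$ satisfies $\mu_{2^{-j}}(S_j)\le2^{-j}$. Decompose each block by (ii). The sum $h_j$ of the $a_k^*a_k$ over that block satisfies $\mu_{A2^{-j}}(h_j)\le B^24^{-j}$. By \eqref{sing}, $\sum h_j$ converges in measure, and by positivity so does $\sum a_k^*a_k$. The row part is treated in the same way.

Conversely, fix $\vp>0$ and let $e=1_{[0,\vp]}(\sum_m^na_k^*a_k)$. Then $\|\sum_m^nr_k\otimes a_ke\|_2^2\le\vp\tau(1)$, while $\tau(1-e)\to0$ as $m,n\to\infty$. So $\sum r_k\otimes a_k$ is Cauchy in measure, and likewise $\sum r_k\otimes b_k$.
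\end{proof}

\begin{rem}
Let us describe the idea of the proof. Since $g_t$ is a contraction, $Z=\sum\xi_k\otimes z_k$ has smaller singular numbers than $S/t$. Where $g_t$ is bounded below, \eqref{dys} shows that $x$ is of size $O(t)$. Where $g_t$ is small, \eqref{dys} shows that $z$ is normalized as in Lemma \ref{pz}. This forces $Z$, and hence $S/t$, to have many large singular numbers, so the second region has small trace. We then arrange the resulting projections in a chain and split $x$ into its two triangular parts.

Several ingredients have precedents. Rescaling a family of matrices is the operator scaling of Gurvits \cite{G}, and the equation of \cite{HRS} is used in \cite{HMS} to compute non-commutative ranks. Khintchine inequalities are applied to compressions by projections in \cite{DR,C1}. Triangular splittings along a chain of projections occur in the weak type martingale inequalities of \cite{Ra}.
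\end{rem}

We begin with a single level. Let $\delta,\kappa$ be as in Lemma \ref{pz}, and put $K=\kappa+1$ and $L=4/\delta$.

\begin{lem}\label{level}
For every $s>0$ there is a projection $Q\in M$ such that
$$\tau(1-Q)\le Ks\quad\text{and}\quad\|QxQ\|_{rc}\le L\mu_s(S).$$
\end{lem}

\begin{proof}
There is a projection $h$ with $\tau(1-h)\le s$ such that all the $hx_kh$ are bounded. Replacing $x$ by $hxh$ does not increase $\mu_s(S)$, and at the end we can replace $Q$ by $Q\wedge h$. So it suffices to treat bounded $x$, with $\kappa$ in place of $K$.

Let $t>0$ satisfy $\delta t\ge\mu_s(S)$, and let $g_t$ and $z$ be as in Lemma \ref{scal}. We claim that for any projection $e$ of finite trace
\begin{equation}\label{claim}
\tau(eg_t)\le\tfrac14\tau(e)\quad\Longrightarrow\quad\tau(e)\le\kappa s.
\end{equation}
Indeed, \eqref{dys} then gives $\|ze\|_2^2+\|ez\|_2^2=\tau(e(1-g_t))\ge\frac34\tau(e)$. Hence Lemma \ref{pz} applies to $w=ze$ or to $w=ez$. In both cases $tW$ is obtained by multiplying $S$ by contractions on the left and on the right. Therefore
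$$\tau(e)\le\kappa\lambda_\delta(W)\le\kappa\lambda_{\delta t}(S)\le\kappa s.$$

If $\mu_s(S)>0$, take $t=\mu_s(S)/\delta$ and $Q=1_{[\frac14,1]}(g_t)$. By \eqref{claim} and semifiniteness, $\tau(1-Q)\le\kappa s$. The operator $y=g_t^{-1/2}Q$ has norm at most $2$ and $QxQ=t\,y^*zy$. Thus $\|QxQ\|_{rc}\le4t$.

If $\mu_s(S)=0$, then \eqref{claim} holds for all $t>0$. Let $g_0$ be the decreasing limit of $g_t$ as $t\downarrow0$, and let $Q$ be its support. Since $g_0\le g_t$, we have $\|g_0^{1/2}x_kg_0^{1/2}\|\le\|g_t^{1/2}x_kg_t^{1/2}\|\le t$ for all $t$, so $QxQ=0$. If $e\le1-Q$ has finite trace, then $\tau(eg_t)\to0$ by normality, and \eqref{claim} gives $\tau(e)\le\kappa s$. Hence again $\tau(1-Q)\le\kappa s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take $A=4K$ and $B=4L/\sqrt3$. In the Rademacher case $K=19$ and $L=8\sqrt2$, so $A=76$ and $B<27$.

For $n\in\Z$ let $Q_n$ be given by Lemma \ref{level} with $s=2^n$, and let $Q_n'=\bigwedge_{m\le n}Q_m$. These projections decrease with $n$, and
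$$\tau(1-Q_n')\le2K2^n,\qquad\|Q_n'xQ_n'\|_{rc}\le L\mu_{2^n}(S).$$
Let $j\in\Z$. If $0<\lambda_{2^j}(S)<\infty$, put $E_j=Q_n'$, where $n$ is the least integer with $\lambda_{2^j}(S)\le2^n$. Put $E_j=0$ if $\lambda_{2^j}(S)=\infty$, and $E_j=1$ if $\lambda_{2^j}(S)=0$. Then $(E_j)$ is non-decreasing and
\begin{equation}\label{chain}
\tau(1-E_j)\le A\lambda_{2^j}(S),\qquad\|E_jxE_j\|_{rc}\le L2^j.
\end{equation}
When $\lambda_{2^j}(S)=0$, the second inequality holds because $Q_n'xQ_n'\to x$ in measure as $n\to-\infty$. We obtain (i) by setting $P_t=E_j$ for $2^{j-1}<t\le2^j$.

For (ii), let $d_j=E_j-E_{j-1}$ and define
$$a=\sum_{j\in\Z}E_jxd_j,\qquad b=\sum_{j\in\Z}d_jxE_{j-1}.$$
By \eqref{chain} these series converge in norm at $-\infty$. They converge in measure at $+\infty$, since $\tau(1-E_j)\to0$. We have
\begin{equation}\label{tel}
E_jxd_j+d_jxE_{j-1}=E_jxE_j-E_{j-1}xE_{j-1}.
\end{equation}
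As $E_jxE_j$ tends in measure to $x$ at $+\infty$ and to $0$ at $-\infty$, it follows that $a+b=x$.

Let $C_i$ be the column matrix with entries $E_ix_kd_i$. Then $\|C_i\|\le L2^i$, and $C_iC_{i'}^*=0$ for $i\ne i'$. Therefore
$$\big\||a|_cE_j\big\|^2=\Big\|\sum_{i\le j}C_i\Big\|^2\le\sum_{i\le j}L^24^i=\tfrac43L^24^j.$$
If $2^{j-1}<t\le2^j$, this gives $\||a|_cE_j\|\le Bt$. By \eqref{sing} and \eqref{chain},
$$\lambda_{Bt}(|a|_c)\le\tau(1-E_j)\le A\lambda_t(S).$$
The same argument applied to $(b_k^*)$ bounds $\lambda_{Bt}(|b|_r)$.
\end{proof}

\begin{rem}
We have not tried to optimize $A$ and $B$. The sum $r_1+r_2$ shows that $A\ge2$ is necessary in (ii). For matrices, the limit $t\to0$ in (ii) recovers, with a larger constant, the known fact that the non-commutative rank of a matrix space is at most twice its commutative rank \cite{FR}.
\end{rem}

\begin{rem}
Let $U=\sum u_k\otimes x_k$, where the $u_k$ are free Haar unitaries. The inequality $\|\sum u_k\otimes y_k\|\le2\max\{\||y|_c\|,\||y|_r\|\}$ of \cite{HP} and (i) give $\|P_tUP_t\|\le2Bt$. The support of $|U-P_tUP_t|$ has trace at most $2\tau(1-P_t)$. Hence
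$$\lambda_{2Bt}(U)\le2A\lambda_t(S).$$
So, up to constants, the free sums have the smallest distribution functions among all systems satisfying $(K_q)$.
\end{rem}

\section{Maurey's factorization with a single density, $\pmb{0<p<1}$}\label{s3}

In this section $0<p\le1$ and $\alpha=\frac1p-\frac12$. A density is an element $f\in L_1(\tau)_+$ with $\tau(f)=1$. Maurey \cite{Ma} proved that a bounded operator from a Hilbert space to a commutative $L_p$-space is a bounded operator into $L_2$ followed by multiplication by $f^\alpha$, for some density $f$. The non-commutative analogue is known for $1\le p<2$ (see \cite{LPX,P}), and it was conjectured for $p<1$ in \cite[\S5]{P}. An averaged form is proved in \cite[Theorem 3.3]{PR}. As explained in \cite[Remark 3.4]{PR}, the obstacle to merging the densities is that $t\mapsto t^{-2\alpha}$ is not operator convex when $p<1$.

We get around this by replacing a density with a sequence of positive contractions, one for each level, and by using geometric means in place of arithmetic ones. Convexity along geometric means is familiar in operator scaling; see \cite{AGLOW}.

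For $0\le g\le1$ in $M$ we put
$$\ell(g)=\sum_{n\ge1}\tfrac1n\|1-g\|_n^n=\tau(-\log g),\qquad\psi(g)=\sum_{n\ge2}\tfrac1n\|1-g\|_n^n=\tau(g-1-\log g).$$
Let $\cl C$ be the set of those $g$ with $\ell(g)<\infty$. The geometric mean of two positive invertible operators is
$$g_0\#g_1=g_0^{1/2}\big(g_0^{-1/2}g_1g_0^{-1/2}\big)^{1/2}g_0^{1/2}.$$
It extends to all positive operators, and is monotone and continuous under decreasing strong limits \cite{KA}.

\begin{lem}\label{geo}
Let $g_0,g_1\in\cl C$. Then $g=g_0\#g_1$ belongs to $\cl C$, and
\begin{equation}\label{g1}
\psi(g)+\tfrac18\|g_0-g_1\|_2^2\le\tfrac12\big(\psi(g_0)+\psi(g_1)\big).
\end{equation}
Moreover, for any $x\in L_p(\tau)$ we have, infinite values being allowed,
\begin{equation}\label{g2}
\|g^{1/2}xg^{1/2}\|_2^2\le\tfrac12\big(\|g_0^{1/2}xg_0^{1/2}\|_2^2+\|g_1^{1/2}xg_1^{1/2}\|_2^2\big).
\end{equation}
\end{lem}

\begin{proof}
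We first check three properties:
\begin{itemize}
\item[(a)] $g\le\frac12(g_0+g_1)-\frac18(g_0-g_1)^2$;
\item[(b)] $\ell(g)\le\frac12(\ell(g_0)+\ell(g_1))$;
\item[(c)] $g=g_0^{1/2}vg_1^{1/2}$ for a contraction $v\in M$.
\end{itemize}
Suppose that $g_0,g_1$ are invertible. Then $gg_0^{-1}g=g_1$ and $gg_1^{-1}g=g_0$. This gives (c) with $v$ unitary. It also gives, for $i=0,1$,
$$g_0+g_1-2g=(g_i-g)g_i^{-1}(g_i-g)\ge(g_i-g)^2.$$
Since $(g_0-g_1)^2\le2(g_0-g)^2+2(g_1-g)^2$, we get (a).

Property (b) holds with equality, by multiplicativity of the determinant. Explicitly, put $c=g_0^{-1/2}g_1g_0^{-1/2}$ and $h_s=g_0^{1/2}c^sg_0^{1/2}$. This is a smooth path of positive invertible elements of $1+(L_1(\tau)\cap M)$, and
$$\frac d{ds}\tau(\log h_s)=\tau(h_s^{-1}h_s')=\tau(\log c).$$
So $\tau(\log h_s)$ is affine in $s$, while $h_0=g_0$, $h_{1/2}=g$ and $h_1=g_1$.

In general, apply this to $g_i+\vp(1-g_i)$, for which $\ell$ is at most $\ell(g_i)$, and let $\vp\downarrow0$. Then (a) passes to the limit. So does (b), because each $\|\cdot\|_n$ is weak$^*$ lower semicontinuous on $M$. For (c), take a weak$^*$ cluster point of the unitaries.

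By (a) and (b) we have $g\in\cl C$. As $\psi(g)=\ell(g)-\tau(1-g)$, they also give \eqref{g1}.

To prove \eqref{g2} we may assume that $y_i=g_i^{1/2}xg_i^{1/2}$ is in $L_2(\tau)$ for $i=0,1$. Put $y=g^{1/2}xg^{1/2}$ and $w=vy_1v^*y_0^*$. Using (c) and its adjoint alternately, we find
$$(y^*y)^{n+1}=g^{1/2}x^*(gxgx^*)^ng\,xg^{1/2}=g^{1/2}x^*g_0^{1/2}\,w^n\,vg_1^{1/2}xg^{1/2}.$$
With $\rho_n=(n+2/p)^{-1}$, H\"older's inequality yields
$$\tau\big((y^*y)^{(n+1)\rho_n}\big)\le\|x\|_p^{2\rho_n}\|w\|_1^{n\rho_n}.$$
Let $n\to\infty$. By Fatou's lemma, $\|y\|_2^2\le\|w\|_1\le\|y_0\|_2\|y_1\|_2$, which implies \eqref{g2}.
\end{proof}

\begin{thm}\label{maurey}
There is an absolute constant $C$ with the following property. Let $0<p\le1$, let $X$ be a normed space, and let $u:X\to L_p(\tau)$ be a linear map such that
\begin{equation}\label{type}
\Big\|\sum r_k\otimes u(h_k)\Big\|_p\le\Big(\sum\|h_k\|^2\Big)^{\frac12}
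\end{equation}
for all finite sequences $(h_k)$ in $X$. Then there are a density $f$ and a linear map $v:X\to L_2(\tau)$ with $\|v\|\le C^{1/p}$ such that
$$\forall h\in X\qquad u(h)=f^\alpha v(h)+v(h)f^\alpha.$$
In particular this applies to every contraction $u$ from a Hilbert space to $L_p(\tau)$ and, after normalization, to every bounded $u$ defined on a Banach space of type $2$.
\end{thm}

\begin{proof}
Let $\cl X$ be the image under $u$ of the unit ball of $X$. For $g=(g_j)\in\cl C^{\Z}$ and $x\in L_p(\tau)$ put
$$\Psi(g)=p\sum_{j\in\Z}2^j\psi(g_j),\qquad R(g,x)=\sum_{j\in\Z}2^{-2\alpha j}\|g_j^{1/2}xg_j^{1/2}\|_2^2.$$
Let $C_0=12A(1+B^2)$, where $A=76$ and $B=27$.

\medskip\noindent\textbf{Step 1.} \emph{If $\|\sum r_k\otimes x_k\|_p\le1$, there is $g\in\cl C^\Z$ with $\Psi(g)+\sum_kR(g,x_k)\le C_0$.}

Apply Theorem \ref{main}(i) to $x=(x_k)$. Put $E_i=P_{2^{i/p}}$ and $d_i=E_i-E_{i-1}$. Then
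$$\sigma:=\sum_i2^i\tau(d_i)\le2A\sum_i2^i\lambda_{2^{i/p}}(S)\le4A\|S\|_p^p\le4A.$$
Define $g_j=E_j+\sum_{i>j}2^{-2(i-j)/p}d_i$. We have
$$\Psi(g)\le p\sum_j2^j\ell(g_j)=2\log2\sum_i\tau(d_i)\sum_{j<i}(i-j)2^j=(4\log2)\,\sigma\le3\sigma.$$
In particular every $g_j$ is in $\cl C$.

As in \eqref{tel}, $x$ is the sum in measure of the blocks $E_ixd_i$ and $d_ixE_{i-1}$. The bound on $\|E_ixE_i\|_{rc}$ gives
$$\|E_ixd_i\|_2^2+\|d_ixE_{i-1}\|_2^2\le B^22^{2i/p}\tau(d_i).$$
Since $g_j$ commutes with all the $E_i$, these blocks stay orthogonal after multiplication by $g_j^{1/2}$ on both sides. Hence
$$\|g_j^{1/2}xg_j^{1/2}\|_2^2\le B^2\sum_i2^{2\min(i,j)/p}\tau(d_i).$$
As $2\alpha=\frac2p-1\ge1$, we have
$$\sum_j2^{-2\alpha j}2^{2\min(i,j)/p}=\sum_{j\le i}2^j+2^i\sum_{m\ge1}2^{-2\alpha m}\le3\cdot2^i.$$
Thus $\sum_kR(g,x_k)\le3B^2\sigma$, and Step 1 follows.

\medskip\noindent\textbf{Step 2.} \emph{For a finite non-empty set $F\subset\cl X$, let $I_F(g)=\Psi(g)+\max_{x\in F}R(g,x)$ and $V_F=\inf_gI_F(g)$. Then $V_F\le C_0$.}

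This is Ky Fan's minimax argument \cite{Fan}. Let $D$ be the set of $y\in\mathbb R^F$ for which some $g$ satisfies $\Psi(g)+R(g,x)\le y_x$ for all $x\in F$. Applying Lemma \ref{geo} in each coordinate $j$, we see that $D$ is midpoint convex. So its closure is convex. It is also stable under the addition of non-negative vectors.

Let $\pi$ be a strictly positive probability vector on $F$. By \eqref{type}, Step 1 applies to the family $(\sqrt{\pi_x}\,x)_{x\in F}$. It produces $y\in D$ with $\sum\pi_xy_x\le C_0$.

Suppose that $(C_0,\dots,C_0)\notin\overline D$. Separation gives a probability vector $\pi'$ and a number $C'>C_0$ such that $\sum\pi'_xy_x\ge C'$ on $D$. For $0<\vp<1$ we can choose $\pi\ge(1-\vp)\pi'$ above, and we get $(1-\vp)C'\le C_0$. For small $\vp$ this is a contradiction.

\medskip\noindent\textbf{Step 3.} \emph{There are $g_j\in M$ with $0\le g_j\le1$ such that}
\begin{equation}\label{unif}
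p\sum_j2^j\psi(g_j)\le C_0,\qquad\sup_{x\in\cl X}\sum_j2^{-2\alpha j}\|g_jxg_j\|_2^2\le C_0.
\end{equation}

The numbers $V_F$ increase with $F$. Let $V\le C_0$ be their supremum, and choose an increasing sequence of finite sets $F_n$ with $V_{F_n}\ge V-\frac1n$. The sets
$$\cl N_n=\big\{g\in\cl C^\Z:\ I_{F_n}(g)\le V+\tfrac1n\big\}$$
are non-empty and decreasing. If $g,g'\in\cl N_n$, Lemma \ref{geo} gives
$$V-\tfrac1n\le I_{F_n}\big((g_j\#g_j')_j\big)\le V+\tfrac1n-\frac p8\sum_j2^j\|g_j-g_j'\|_2^2.$$
Consequently, for any choice of $g^{(n)}\in\cl N_n$, the sequence $1-g_j^{(n)}$ converges in $L_2(\tau)$ to a limit $1-g_j$ that does not depend on the choice. Being bounded in $M$, it converges in $L_m(\tau)$ for every $2\le m<\infty$, and $0\le g_j\le1$. Fatou's lemma gives the first half of \eqref{unif}.

Given $x\in\cl X$, we can choose $g^{(n)}$ with $I_{F_n\cup\{x\}}(g^{(n)})\le V+\frac1n$. Then $g^{(n)}\in\cl N_n$, so $g_j^{(n)}xg_j^{(n)}\to g_jxg_j$ in measure. Also
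$$\sum_j2^{-2\alpha j}\|g_j^{(n)}xg_j^{(n)}\|_2^2\le R(g^{(n)},x)\le V+\tfrac1n.$$
The second half of \eqref{unif} follows by lower semicontinuity.

\medskip\noindent\textbf{Step 4.} \emph{Construction of the density.}

Let $Q_j=1_{[8^{-1/p},1]}(g_j)$. For $s<8^{-1/p}$ we have $s-1-\log s\ge\frac2p-1\ge\frac1p$. So \eqref{unif} gives $\sum_j2^j\tau(1-Q_j)\le C_0$. We now put
$$E_j=\bigwedge_{i\ge j}Q_i,\qquad d_j=E_j-E_{j-1},\qquad d_{-\infty}=\bigwedge_jE_j.$$
Then $\tau(1-E_j)\to0$ as $j\to+\infty$. Since $E_{j-1}=E_j\wedge Q_{j-1}$, Kaplansky's formula gives $\tau(d_j)\le\tau(1-Q_{j-1})$. Hence $w=\sum_{j\in\Z}2^jd_j$ satisfies $\tau(w)\le2C_0$.

For $x\in\cl X$ we have $\|E_jxE_j\|_2\le\|Q_jxQ_j\|_2\le64^{1/p}\|g_jxg_j\|_2$, so
\begin{equation}\label{last}
\sum_j2^{-2\alpha j}\|E_jxE_j\|_2^2\le64^{2/p}C_0.
\end{equation}
In particular $d_{-\infty}xd_{-\infty}=0$. With the convention $2^{-\infty}=0$, define
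$$y(x)=\sum_{(i,j)\ne(-\infty,-\infty)}\frac{d_ixd_j}{2^{\alpha i}+2^{\alpha j}},$$
where $i$ and $j$ run over $\Z\cup\{-\infty\}$. The terms are orthogonal in $L_2(\tau)$. Grouping them according to $\max(i,j)$ shows that $\|y(x)\|_2^2$ is at most the left side of \eqref{last}.

The compressions of $x$ and of $w^\alpha y(x)+y(x)w^\alpha$ by $E_n$ lie in $L_2(\tau)$ and have the same blocks, so they are equal. Letting $n\to\infty$, we get
$$x=w^\alpha y(x)+y(x)w^\alpha.$$
The formula for $y(x)$ is linear in $x\in u(X)$. If $w=0$, then $u=0$ and there is nothing to prove. Otherwise put $f=w/\tau(w)$ and $v(h)=\tau(w)^\alpha y(u(h))$. Then
$$\|v\|\le(2C_0)^\alpha\,64^{1/p}C_0^{1/2}\le(128\,C_0)^{1/p},$$
which completes the proof.
\end{proof}

\begin{rem}
Conversely, by H\"older's inequality such a factorization implies \eqref{type} up to the factor $2^{1/p}\|v\|$. So \eqref{type}, with an arbitrary constant, characterizes the maps that factor in this way.
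\end{rem}

\section{The best exponent in the H\"older inequality}\label{s4}

In this section $0<p<s\le\infty$ and $0<\theta<1$, and we set
$$\alpha=\frac1p-\frac1s,\qquad\frac1q=\frac{1-\theta}p+\frac\theta s.$$
For a density $f$, inequality (2.2) in \cite[Theorem 2.1]{PR} states that
\begin{equation}\label{hol}
\big\|f^{\alpha(1-\theta)}x\pm xf^{\alpha(1-\theta)}\big\|_q\le C\big\|f^\alpha x\pm xf^\alpha\big\|_p^{\sigma}\,\|x\|_s^{1-\sigma}
\end{equation}
holds with $\sigma=\frac R2(1-\theta)$ whenever $0<R<p<1$. Ricard later reached $\sigma=1-\theta$ when $s=\infty$ \cite{R1}. For the plus sign and any $s$, his inequality in \cite{R2} gives every $\sigma<1-\theta$ by complex interpolation. We obtain the endpoint for both signs and all $s$, including the case $s=2$ asked about in \cite{PR}. We do not consider the variant with additional unitaries in \cite[(2.1)]{PR}.

The expansion of Schur multipliers used below is in the spirit of \cite{R1}. To handle finite $s$, we choose the cut-off level separately for each singular number; compare \cite{AP}.

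\begin{thm}
There is $C=C(p,s,\theta)$ such that \eqref{hol} holds with $\sigma=1-\theta$ for all $f\in L_1(\tau)_+$ and $x\in L_s(\tau)$. No larger $\sigma$ is possible, even for densities.
\end{thm}

\begin{proof}
Call a function $m(a,b)$ \emph{tame} if it can be written as $\sum_{n\ge1}c_nu_n(a)v_n(b)$, where $|u_n|,|v_n|\le1$ and $0\le c_n=O(n^{-N})$ for every $N$. Fix the sign and put $\gamma=1-\theta$.

We claim that $m(a,b)=(a^\gamma\pm b^\gamma)/(a\pm b)$ is tame on $[1,\infty)^2$. For the minus sign,
$$m(e^u,e^v)=e^{-\theta(u+v)/2}\,\frac{\sinh(\gamma(u-v)/2)}{\sinh((u-v)/2)},$$
and for the plus sign $\sinh$ is replaced by $\cosh$. This function is holomorphic for $|\Im u|,|\Im v|<1$, where it is $O(e^{-\theta\max(\Re u,\Re v)})$. By Cauchy's estimates, each of its derivatives satisfies a bound of the same form on $\mathbb R^2$.

For integers $i,j\ge0$, multiply it by a translate of a fixed smooth cut-off equal to $1$ on $[i,i+1]\times[j,j+1]$, and expand the product in a Fourier series on a square of side $3$. The coefficient of index $(k,l)$ is
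$$O\big(e^{-\theta\max(i,j)}(1+|k|+|l|)^{-N}\big)$$
for every $N$. Restrict each series to $[i,i+1)\times[j,j+1)$ and sum over $i,j$. We obtain an expansion of $m$ in products of functions of one variable bounded by $1$, with coefficients in $\ell_\rho$ for every $\rho>0$. Arranging them in decreasing order of modulus proves the claim.

The function $h(a)=a^\gamma-(1+a)^\gamma$ is bounded by $1$ in modulus on $[0,\infty)$. For $a,b\ge0$ we have
\begin{align*}
a^\gamma\pm b^\gamma&=m(1+a,1+b)\big((a\pm b)+(1\pm1)\big)+h(a)\pm h(b)\\
&=m_1(a,b)(a\pm b)+m_2(a,b),
\end{align*}
where $m_1$ and $m_2$ are tame on $[0,\infty)^2$. We may use the same sequence $(c_n)$ for both.

By spectral approximation and H\"older's inequality, we may assume that $d=f^\alpha$ has finite spectrum. Put $T=dx\pm xd$ and $Y=d^\gamma x\pm xd^\gamma$. Given $\omega>0$, apply the last identity to the pairs of eigenvalues of $d/\omega$. This gives
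$$Y=\sum_nc_n\big(\omega^{-\theta}U_nTV_n+\omega^{1-\theta}U_n'xV_n'\big).$$
Here $U_n,V_n,U_n',V_n'$ are contractions in $M$, and $(c_n)$ depends neither on $\omega$ nor on $d$. The series converges in the finite dimensional span of the spectral blocks of $x$.

For $y\in L_0(\tau)$ let $\widetilde y(t)=\sum_nc_n\mu_{t/(4n^2)}(y)$. Since $\sum_n2/(4n^2)<1$, \eqref{sing} yields
$$\mu_t(Y)\le\omega^{-\theta}\widetilde T(t)+\omega^{1-\theta}\widetilde x(t).$$
Taking the infimum over $\omega$ for each $t$, we obtain
$$\mu_t(Y)\le2\,\widetilde T(t)^{1-\theta}\,\widetilde x(t)^\theta.$$
The function $t\mapsto\mu_{t/(4n^2)}(y)$ has quasi-norm $(4n^2)^{1/\rho}\|y\|_\rho$ in $L_\rho(0,\infty)$. By the rapid decay of $(c_n)$, we have $\|\widetilde y\|_\rho\le C(\rho,\theta)\|y\|_\rho$ for $0<\rho\le\infty$. The scalar H\"older inequality now gives \eqref{hol} with $\sigma=1-\theta$.

For the last assertion, take $f=\mathrm{diag}(\vp,0,1-\vp)$ and $x=e_{12}$ in the $3\times3$ matrices. Then \eqref{hol} reads $\vp^{\alpha(1-\theta)}\le C\vp^{\alpha\sigma}$, which forces $\sigma\le1-\theta$.
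\end{proof}

\section{The constant for complex Gaussian variables}\label{s5}

The exponential growth of $\beta_p$ as $p\to0$ is unavoidable for the Rademacher functions, but not for all systems. Let $(\gamma_k)$ be independent standard complex Gaussian variables, so that $\E|\gamma_k|^2=1$. Gaussian integration by parts is a standard route to the upper Khintchine inequality for large $p$. In its complex form it also gives the lower one for small $p$.

\begin{thm}
For $0<p\le1$ and any finite sequence $x$ in $L_p(\tau)$,
$$|||x|||_p\le\sqrt{2/p}\ \Big\|\sum\gamma_k\otimes x_k\Big\|_p.$$
\end{thm}

\begin{proof}
By density and the $p$-triangle inequality, we may assume that $\tau$ is finite and $x_k\in M$. We view $S=\sum\gamma_kx_k$ as a random element of $M$. For each sample, let $\mathsf L$ be left multiplication by $|S^*|$ and let $\mathsf R$ be right multiplication by $|S|$. These are commuting positive operators on $L_2(\tau)$. Let $\nu$ be the sum over $k$ of their joint spectral measures at the vectors $x_k$.

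For $u>0$ a direct computation gives
$$\frac\partial{\partial\bar\gamma_k}\big((u+S^*S)^{-1}S^*\big)=u\,(u+S^*S)^{-1}x_k^*(u+SS^*)^{-1}.$$
Apply $\E(\gamma_kF)=\E(\partial F/\partial\bar\gamma_k)$ to $F=\tau(x_k(u+S^*S)^{-1}S^*)$ and sum over $k$. This gives
$$\E\,\tau\Big(\frac{|S|^2}{u+|S|^2}\Big)=\E\int\frac u{(u+s^2)(u+t^2)}\,d\nu(s,t).$$
We integrate in $u$ using $s^p=c_p\int_0^\infty\frac{s^2}{u+s^2}u^{\frac p2-1}du$. By Tonelli's theorem,
\begin{equation}\label{ibp}
\E\,\tau(|S|^p)=\E J,\qquad\text{where}\quad J=\int\frac{s^p-t^p}{s^2-t^2}\,d\nu(s,t).
\end{equation}
The integrand is extended by continuity to $s=t>0$, and equals $+\infty$ at $(0,0)$.

Its reciprocal is the mean of the convex function $w\mapsto\frac2pw^{\frac2p-1}$ between $t^p$ and $s^p$, so it is at most $(s^{2-p}+t^{2-p})/p$. Therefore, for each sample with $J<\infty$, the elements
$$y_k=\frac{\mathsf R^{1-p/2}}{\mathsf L^{2-p}+\mathsf R^{2-p}}\,x_k,\qquad y_k'=\frac{\mathsf L^{1-p/2}}{\mathsf L^{2-p}+\mathsf R^{2-p}}\,x_k$$
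are well defined in $L_2(\tau)$, and
$$\|y\|_2^2+\|y'\|_2^2=\int\frac{d\nu(s,t)}{s^{2-p}+t^{2-p}}\le\frac Jp.$$
We have $x=y|S|^{1-p/2}+|S^*|^{1-p/2}y'$. Regard the first term as a column and the second as a row. H\"older's inequality gives, almost surely,
$$|||x|||_p\le\big(\|y\|_2+\|y'\|_2\big)\,\tau(|S|^p)^{\frac1p-\frac12}\le(2J/p)^{\frac12}\,\tau(|S|^p)^{\frac1p-\frac12}.$$
Raise this to the power $p$ and take expectations. By H\"older's inequality and \eqref{ibp}, we get $|||x|||_p^p\le(2/p)^{p/2}\,\E\,\tau(|S|^p)$.
\end{proof}

\begin{rem}
For $p=1$ the constant $\sqrt2$, and its optimality, are due to Haagerup and Musat \cite{HM}. We do not know whether the best Gaussian constant stays bounded as $p\to0$, as it does in the scalar case.
\end{rem}

\end{document}
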